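\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{conjecture}{Conjecture}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\R}{\mathbb{R}}

\title[Lower bounds on nodal sets]{Lower bounds on nodal sets of eigenfunctions\\ via the variation of the amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We bound the nodal volume of a Laplacian eigenfunction from below by the integral of the reciprocal of its
doubling radius. On a smooth manifold the two quantities are comparable for every eigenfunction. The lower
bound only requires a $C^\alpha$ metric with $\alpha>\frac{n-3}{n-1}$, so Yau's lower bound holds in a range
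where unique continuation fails, and for all H\"older metrics in dimension three. Locally, doubling index
$\mathcal N$ forces nodal volume $\gtrsim \mathcal N^{1-\theta}$, where $\theta=(n-2)\frac{1-\alpha}{1+\alpha}$.
This is linear for Lipschitz coefficients. Examples show that the exponent is optimal, and that
Nadirashvili's conjecture is false for $\alpha<\frac{n-3}{n-1}$.
\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 3$, and let $u\not\equiv0$ be a real solution of
$$-\Delta_g u=\lambda u,\qquad \lambda>0,$$
with nodal set $Z=\{u=0\}$. Yau \cite{yau} conjectured that $\HH(Z)\sim\lambda^{1/2}$, and Donnelly \& Fefferman \cite{df}
proved this for analytic metrics. For smooth metrics, Colding \& Minicozzi \cite{cm} obtained
$$\HH(Z)\gtrsim\lambda^{\frac{3-n}{4}}.$$
Among the later proofs of this estimate are one by Sogge \& Zelditch \cite{sz} and one by Steinerberger \cite{st}, who used the heat flow.
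It was superseded by the following result.

\begin{thm}[Logunov \cite{lo}] If $g$ is smooth, then $\HH(Z)\gtrsim\lambda^{1/2}$.
\end{thm}

The exponent cannot be raised. However, $\lambda^{1/2}$ is not always the true size of $Z$: the recent preprints \cite{oa}
give smooth counterexamples to the upper bound in Yau's conjecture. A lower bound that is accurate for each eigenfunction
has to take the growth of $u$ into account. On surfaces, bounds in terms of growth are due to Roy-Fortin \cite{rf}.

Logunov's theorem rests on his proof of Nadirashvili's conjecture: a harmonic function that vanishes at the center of a unit ball has
nodal volume $\gtrsim1$ there (see also \cite{lwy}). Let
$$\mathcal N=\log\frac{\sup_{B_1}|u|}{\sup_{B_{1/2}}|u|}$$
be the doubling index. Logunov, Priya \& Sartori \cite{lps} improved the bound to $c_\epsilon\mathcal N^{1-\epsilon}$ in $\R^n$
and conjectured a linear bound. This was proved very recently.

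\begin{thm}[Wang \cite{wa}] If $u\not\equiv 0$ is harmonic in $B_4\subset\R^n$ and $u(0)=0$, then $\HH(Z\cap B_2)\gtrsim\mathcal N$.
\end{thm}

Wang's proof uses holomorphic extension and is confined to the Euclidean Laplacian. Moreover, \cite{lo,lps,wa} all rely on
quantitative unique continuation. This is available for Lipschitz coefficients \cite{gl}, but unique continuation
fails in every H\"older class $C^\alpha$ with $\alpha<1$ \cite{pl,mi,ma,fi}.\\

In this paper we prove a lower bound that has the right order for every eigenfunction on a smooth manifold, and we extend the linear
bound to Lipschitz coefficients. The argument continues to work below Lipschitz regularity, where we know of no earlier proof
of Yau's lower bound for $n\geq3$. There we determine the optimal power of $\mathcal N$, and the H\"older exponent at which
Nadirashvili's conjecture stops being true. The results of \cite{lo,lps,wa} are not used in the proofs.

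\section{Idea and statement of results}

\subsection{The main idea.}
Let $\rho(x)$ be the scale below which the doubling index near $x$ stays under a large constant $N_0$. Let $v(x)$ be the logarithm
of the amplitude of $u$ at that scale. Away from the zeros, Harnack's inequality gives $|\nabla v|\leq C/\rho$ with $C$ independent of $N_0$.
Near a zero, bounded doubling produces nodal volume. Hence
$$\int|\nabla v|\leq C\int\frac1\rho+C(N_0)\HH(Z).$$
On the other hand, $u$ grows by a factor of about $e^{N_0}$ over the distance $\rho$, and we show that this is visible in the total variation of $v$:
$$\int\frac1\rho\leq \omega(N_0)\int|\nabla v|+C,\qquad \omega(N_0)\to0\quad\text{as }N_0\to\infty .$$
For large $N_0$ both integrals are therefore controlled by $1+\HH(Z)$. The danger in the second inequality is that the growth
takes place along a very thin tube. The regularity of the coefficients decides how thin such a tube can be.

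The closest earlier idea is Wang's comparison of the nodal volume with a fractional moment of $\nabla\log|u|$ \cite{wa}. Our choice of
scales is related to the stable growth of \cite{lps}.

\subsection{Bounds on nodal sets.}
We write $C^\alpha$ for $C^{0,\alpha}$, so $\alpha=1$ means Lipschitz. Given $D>1$, the \emph{doubling radius} $r_D(x)$ is the
supremum of all $r\in[0,\lambda^{-1/2}]$ such that
$$\sup_{B(y,2s)}|u|\leq D\sup_{B(y,s)}|u|\qquad\text{whenever}\quad d_g(x,y)+s\leq r .$$

\begin{theorem}\label{t1}
Let $g\in C^\alpha$ with $\frac{n-3}{n-1}<\alpha\leq1$. There are constants $c,C,D_0>0$ depending only on $(M,g)$ such that for $D\geq D_0$
$$\HH(Z)\geq c\int_M\frac{dx}{r_D(x)}\geq c\vol(M)\,\lambda^{1/2}.$$
Every ball $B$ of radius at least $C\lambda^{-1/2}$ satisfies $\HH(Z\cap B)\geq c\vol(B)\lambda^{1/2}$. If $g$ is smooth, then
$$\HH(Z)\sim\int_M\frac{dx}{r_D(x)},$$
with constants depending only on $(M,g)$ and $D$.
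\end{theorem}

On a smooth manifold the lower bound therefore cannot be improved by more than a constant factor for any eigenfunction, including those of \cite{oa}.

\subsection{Nodal volume and growth.} For $0<\alpha\leq1$ put
$$\beta=\frac{1-\alpha}{1+\alpha},\qquad\theta=(n-2)\beta .$$
Then $\theta<1$ precisely when $\alpha>\frac{n-3}{n-1}$.

\begin{theorem}\label{t2}
Assume $\theta<1$. Let $A$ be a symmetric matrix field on $B_2\subset\R^n$ with $\Lambda^{-1}I\leq A\leq\Lambda I$ and $[A]_{C^\alpha}\leq\Lambda$.
If $\dv(A\nabla u)=0$ in $B_2$, $u(0)=0$ and $u\not\equiv0$ in $B_{1/2}$, then
$$\HH(Z\cap B_2)\geq c(n,\alpha,\Lambda)\,(1+\mathcal N)^{1-\theta}.$$
\end{theorem}

For $\alpha=1$ the bound is linear, which is optimal because of $\re(x_1+ix_2)^k$. For eigenfunctions it takes the following form.

\begin{corollary}
If $g$ is Lipschitz, there are $c,C,r_0>0$ such that for $x\in M$ and $C\lambda^{-1/2}\leq r\leq r_0$
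$$\HH(Z\cap B(x,2r))\geq c\,r^{n-1}\left(r\lambda^{1/2}+\log\frac{\sup_{B(x,r)}|u|}{\sup_{B(x,r/2)}|u|}\right).$$
\end{corollary}

\subsection{Thin nodal sets.} Neither the exponent $1-\theta$ nor the threshold $\frac{n-3}{n-1}$ in Theorem \ref{t2} can be improved.

\begin{theorem}\label{t3}
Let $n\geq3$, $0<\alpha<1$ and $\epsilon_0>0$. There are symmetric matrix fields $A_J$ with $\|A_J-I\|_{C^\alpha(\R^n)}\to0$ and solutions of
$\dv(A_J\nabla u_J)=0$ with $u_J(0)=0$, whose doubling indices $\mathcal N_J$ tend to infinity, such that
$$\HH(\{u_J=0\}\cap B_2)\leq\mathcal N_J^{\,1-\theta+\epsilon_0}.$$
In particular, if $n\geq4$ and $\alpha<\frac{n-3}{n-1}$, the nodal volume can be arbitrarily small.
\end{theorem}

\subsection{Open questions.} We do not decide whether Nadirashvili's conjecture holds at $\alpha=\frac{n-3}{n-1}$. Also, Theorem \ref{t3} is
local and does not produce a closed manifold on which Yau's lower bound fails. We return to both points in the last section.\\

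Unless stated otherwise, $c$, $C$ and the constants in $\lesssim$ and $\sim$ depend only on $n$ and $\alpha$. We write $\mu(E)=\HH(Z\cap E)$.

\section{Proof of Theorems \ref{t1} and \ref{t2}}

\subsection{Definitions.} Up to Section \ref{concl}, the function $u\in C^1(\overline{B_1})$ solves $\dv(A\nabla u)=0$ in $B_1$, where $A$ is symmetric and
\begin{equation}\label{small}
\|A-I\|_{L^\infty}+[A]_{C^\alpha}\leq\varepsilon .
\end{equation}
The number $\varepsilon$ will be small in terms of $n$ and $\alpha$. We freely use the maximum principle, Harnack's inequality, and the interior
$L^2$--$L^\infty$ and gradient estimates \cite[Chapter 8]{gt}. Since $u$ may vanish to infinite order, we fix $\kappa>0$ and put
$$u_\kappa=\max(|u|,\kappa),\qquad\Phi(x,r)=\sup_{B(x,r)}\log u_\kappa,\qquad N(x,r)=1+\Phi(x,32r)-\Phi(x,r).$$
The last quantity is defined when $B(x,32r)\subset B_1$. The function $\Phi$ is Lipschitz in $(x,r)$. None of the constants below depends on $\kappa$.

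\subsection{A doubling lemma.} For H\"older coefficients the doubling index is almost monotone, provided it is not too large for the scale.
A version in which the admissible scale is exponentially small in the index appears in \cite{hj}. We need the polynomial range.

\begin{lemma}\label{l1}
There are $\eta>0$ and $C_0\geq1$ with the following property. If
\begin{equation}\label{tame}
\varepsilon\,r^\alpha N(x,r)^{\frac{1-\alpha}2}\leq\eta,
\end{equation}
then $N(y,s)\leq C_0N(x,r)$ for all $y\in B(x,r)$ and $s\leq r/2$.
\end{lemma}

\begin{proof}
We use a Carleman estimate with a convexified weight, in the manner of Koch \& Tataru \cite{kt}. Let $N=N(x,r)$, so that
$\Phi(y,20r)-\Phi(y,2r)\leq N$. It suffices to show $\Phi(y,2s)-\Phi(y,s)\lesssim N$ for $s\leq 8r$. This is clear if $s\geq2r$, and also if
$\sup_{B(y,2r)}|u|<\kappa$. In the remaining case we use the coordinates $z=A(y)^{-1/2}(\,\cdot-y)/r$, in which $A(0)=I$ and
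$[A]_{C^\alpha}\leq\varepsilon':=2\varepsilon r^\alpha$. With $S(a)=\sup_{|z|\leq a}|u|$ we have $S(15)\leq e^NS(3)$, and it is enough to prove
\begin{equation}\label{goal}
S(3s)\leq e^{CN}S(0.9s)\qquad\text{for }0<s\leq2 .
\end{equation}

Fix $s$ and pass to the cylinder $\R\times\mathbb S^{n-1}$, with $t=\log|z|$, $e=\partial_t$ and $\nu=\frac{n-2}2$. Gradients and integrals now
refer to the product metric, and matrix fields act on its tangent spaces. Define $m$ and $\psi$ by
$$m(t)=e^{-\alpha|t|}+e^{-\alpha|t-\log s|},\qquad\psi'(t)=-1-\int_t^\infty m .$$
Then $\psi''=m\leq2$, $|m'|\leq m$ and $1\leq-\psi'\leq C$. For a large parameter $\tau$ let
$$\|f\|_\tau^2=\int\big(|\nabla f|^2+\tau^2f^2\big),\qquad\|f\|_{\tau,m}^2=\int m\big(|\nabla f|^2+\tau^2f^2\big),$$
and let $\|\cdot\|_*$ be the norm dual to $\|\cdot\|_\tau$. For a symmetric field $G$ put
$$\mathcal B_G(f,\zeta)=\int G\big(\nabla f-(\tau\psi'+\nu)fe\big)\cdot\big(\nabla\zeta+(\tau\psi'-\nu)\zeta e\big).$$
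This is the Euclidean Dirichlet form of $G$, evaluated at $e^{-\tau\psi-\nu t}f$ and $e^{\tau\psi-\nu t}\zeta$.\\

\textit{Lipschitz coefficients.} Suppose that $|G-I|+|\nabla G|\leq\eta_1m$ with $\eta_1$ small. Then $\mathcal B_G(f,\zeta)=-\langle Pf,\zeta\rangle$,
where $Pf=P_1f+P_2f+O(\tau m)f$ and
$$P_1f=\dv(G\nabla f)+Vf,\quad V=(\tau^2\psi'^2-\nu^2)\,Ge\cdot e,\qquad P_2f=-2\tau X\cdot\nabla f,\quad X=\psi'Ge .$$
We have $\nabla X=m\,e\otimes e+O(\eta_1m)$ and $\dv(VX)=3\tau^2\psi'^2m+O(\eta_1\tau^2m+m)$. For $f\in C_c^\infty$, integration by parts gives
$$\int G\nabla f\cdot\nabla(X\cdot\nabla f)=\int\Big((\nabla_{G\nabla f}X)\cdot\nabla f-\tfrac12(\dv X)\,G\nabla f\cdot\nabla f-\tfrac12(\nabla_XG)\nabla f\cdot\nabla f\Big).$$
Hence, up to errors $O(\eta_1+\tau^{-1})\,\tau\|f\|^2_{\tau,m}$,
\begin{align*}
2\langle P_1f,P_2f\rangle&=\tau\int m\big(4f_t^2-2|\nabla f|^2+6\tau^2\psi'^2f^2\big),\\
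-4\tau\langle P_1f,mf\rangle&=\tau\int m\big(4|\nabla f|^2-4\tau^2\psi'^2f^2\big).
\end{align*}
We add these identities and use $-4\tau\langle P_1f,mf\rangle\leq\|P_1f\|_2^2+4\tau^2\|mf\|_2^2$. This gives
$\tau\|f\|_{\tau,m}^2\leq2\|Pf\|_2^2+C\|f\|^2_{\tau,m}$. So for large $\tau$
\begin{equation}\label{carl}
\tau^{1/2}\|f\|_{\tau,m}\leq2\|Pf\|_2 ,
\end{equation}
and by density this holds for all $f\in H^2$.\\

\textit{Right-hand sides in divergence form} (compare \cite{ip}). Let $f\in H^1$. For a large constant $K$, the form
$\mathcal B_G+K\tau^2\langle\cdot,\cdot\rangle$ is bounded and coercive for $\|\cdot\|_\tau$. So there is $h\in H^1$ with
$$\mathcal B_G(h,\cdot)+K\tau^2\langle h,\cdot\rangle=\mathcal B_G(f,\cdot),\qquad\|h\|_\tau\lesssim\|\mathcal B_G(f,\cdot)\|_* .$$
Then $P(f-h)=-K\tau^2h\in L^2$, so $f-h\in H^2$. Applying \eqref{carl} to $f-h$ yields
\begin{equation}\label{carl2}
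\|f\|_{\tau,m}\lesssim\tau^{1/2}\|\mathcal B_G(f,\cdot)\|_* .
\end{equation}

\textit{H\"older coefficients.} Multiply $A-I$ by a cutoff that equals $1$ for $|z|\leq12$ and $0$ for $|z|\geq15$. Let $G(z)$ be the mollification of $A$ at the
Euclidean scale $\tau^{-1/2}|z|$. Then $G=A=I$ for $|z|\geq30$, while $|z|^\alpha\lesssim m$ for $|z|\leq30$. Consequently
$$|G-I|+|\nabla G|\leq\eta'm,\qquad|G-A|\leq\eta'\tau^{-1/2}m,\qquad\text{where }\eta'=C\varepsilon'\tau^{\frac{1-\alpha}2}.$$
We take $\tau=C_1N$ with a large constant $C_1$. By \eqref{tame}, $\eta'$ is small once $\eta$ is small in terms of $C_1$. Since
$\|\mathcal B_{G-A}(f,\cdot)\|_*\lesssim\eta'\tau^{-1/2}\|f\|_{\tau,m}$, the estimate \eqref{carl2} holds with $A$ in place of $G$.\\

\textit{Proof of \eqref{goal}.} Regard $E=e^{\tau\psi+\nu t}$ as a function of $|z|$, and note that $-C\tau\leq\partial_t\log E\leq-\tau/2$. Let $\chi$ be a
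cutoff with bounded gradient that equals $1$ for $s/2\leq|z|\leq10$ and is supported in $s/3\leq|z|\leq11$. Put $f=E\chi u$. Because $u$ is a solution,
only terms containing $\nabla\chi$ survive in $\mathcal B_A(f,\cdot)$, and
$$\|\mathcal B_A(f,\cdot)\|_*\lesssim E(s/3)S(0.9s)+E(10)S(15).$$
On the annuli $2\leq|z|\leq4$ and $2s\leq|z|\leq4s$ we have $m\geq1/4$ and $\chi=1$. By the maximum principle and the $L^2$--$L^\infty$ estimate,
$$E(4)S(3)+E(4s)S(3s)\lesssim E(s/3)S(0.9s)+E(10)S(15).$$
The last term is at most $(2/5)^{\tau/2}e^NE(4)S(3)$ and is absorbed if $C_1$ is large. As $E(s/3)\leq e^{C\tau}E(4s)$, we obtain \eqref{goal}.
\end{proof}

\subsection{Large values occupy volume.} The next lemma follows the subdivision method of Logunov \& Malinnikova \cite{lm}.

\begin{lemma}\label{l2}
If \eqref{tame} holds with $\eta/C_0$ in place of $\eta$, then $\log u_\kappa\geq\Phi(x,r)-CN(x,r)$ on a subset of $B(x,r)$ of volume $\gtrsim r^n$.
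\end{lemma}

\begin{proof}
Let $N=N(x,r)$ and let $Q_0$ be a cube with center $x$ and diameter $r/2$. For a cube $Q\subset Q_0$ with center $x_Q$ and diameter $d_Q$ put
$$N^*(Q)=\sup\{N(y,s):y\in Q,\ s\leq d_Q\},\qquad\Phi(Q)=\sup_Q\log u_\kappa .$$
Lemma \ref{l1} gives $N^*(Q_0)\leq C_0N$. Hence \eqref{tame} holds for all of these pairs $(y,s)$, and $\Phi(Q_0)\geq\Phi(x,r)-CN$.
Divide $Q$ into $J^n$ equal children. Each child $Q'$ satisfies $N^*(Q')\leq N^*(Q)$ and
\begin{equation}\label{drop}
\Phi(Q)-\Phi(Q')\lesssim N^*(Q)\log J .
\end{equation}

We claim that for a suitable constant $J$, if $N^*(Q)\geq4C_0$, then some child has $N^*(Q')\leq N^*(Q)/2$. Suppose not, and let $d=d_Q/J$.
Every $y\in Q$ lies in a child, so Lemma \ref{l1} gives $N(y,2d)\geq N^*(Q)/(2C_0)$. Hence there is $y'$ with $|y'-y|\leq64d$ and
$$\Phi(y',2d)\geq\Phi(y,64d)\geq\Phi(y,2d)+N^*(Q)/(4C_0).$$
Starting from $x_Q$, we can make $cJ$ such steps inside $Q$. Thus $\Phi(x_Q,d_Q)-\Phi(x_Q,2d)\gtrsim JN^*(Q)$. But the left-hand side is
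$\lesssim N^*(Q)\log J$, which is a contradiction for large $J$.

Now let $Q_0\supset Q_1\supset\dots$ be the successive children containing a uniformly random point of $Q_0$. Let $T$ be the first index with $N^*(Q_T)<4C_0$,
and put $X_k=N^*(Q_k)\mathbf 1_{k<T}$. The claim gives $\mathbb EX_{k+1}\leq(1-\frac12J^{-n})\mathbb EX_k$. So $T$ is finite almost surely and $\mathbb E\sum_kX_k\lesssim N$.
By \eqref{drop} and Markov's inequality, the stopping cubes with $\Phi(Q_T)\geq\Phi(Q_0)-CN$ cover half of $Q_0$. In any stopping cube the gradient estimate gives
$|\nabla u|\lesssim e^{\Phi(Q_T)}/d_{Q_T}$. Therefore $\log u_\kappa\geq\Phi(Q_T)-1$ on a fixed proportion of that cube.
\end{proof}

\subsection{Growth forces variation.} From now on we assume $\theta<1$. The following lemma places no upper bound on the doubling index.

\begin{lemma}\label{l3}
Let $B(x,40r)\subset B_1$. Let $v\geq\log u_\kappa$ be a Lipschitz function on this ball with $v\leq\Phi(x,r)$ on $B(x,r/2)$. If $N(x,r)$ exceeds a sufficiently large
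constant, then
$$\int_{B(x,40r)\cap\{v>\Phi(x,r)\}}|\nabla v|\gtrsim r^{n-1}N(x,r)^{1-\theta}.$$
\end{lemma}

\begin{proof}
We rescale to $x=0$ and $r=1$, which preserves \eqref{small}. Write $N=N(0,1)$ and $f(a)=\Phi(0,a)-\Phi(0,1)$, so that $f(32)\geq N/2$.
We first select an interval on which $f$ at most doubles, as in Domar's argument \cite{do}. Let $h_j=c\,2^{-j(1-\theta)/(n-1)}$, with $c$ chosen so that
$\sum_{j\geq0}h_j=1$. Put $a_0=32$ and $a_{j+1}=a_j+h_j$. As $f$ is bounded, there is a first $j$ with $f(a_{j+1})\leq2f(a_j)$. The numbers $F=f(a_j)\geq2^{j-1}N$ and $h=h_j$ satisfy
\begin{equation}\label{Fh}
F^{1-\theta}h^{n-1}\gtrsim N^{1-\theta}.
\end{equation}

Let $J=\lceil KF^\beta\rceil$ with a large constant $K$, and let $s=h/(100J)$. Divide $[a_j,a_{j+1}]$ into $J$ equal intervals. On at least half of them $f$ increases by at most $2F/J$.
For each such interval, with midpoint $b$, choose $y$ with $|y|=b$ and $\log|u(y)|=\Phi(0,b)$. This is possible by the maximum principle, since $f(b)>0$.
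Then $N(y,s)\leq1+2F/J$. The identity $(1-\beta)\frac{1-\alpha}2=\alpha\beta$ gives
$$s^\alpha N(y,s)^{\frac{1-\alpha}2}\leq F^{-\alpha\beta}\big(3F^{1-\beta}\big)^{\frac{1-\alpha}2}\leq2,$$
so Lemma \ref{l2} applies at $(y,s)$. If $K$ and $N$ are large, it shows that
$$w:=(v-\Phi(0,1))_+\geq F-C(1+2F/J)\geq F/2$$
on a subset of $B(y,s)$ of volume $\gtrsim s^n$. The union $E$ of these subsets has volume $\gtrsim Js^n$.

The balls $B(y,s)$ lie in distinct spherical shells of thickness $100s$. Since $n\geq3$, every point $z'$ satisfies
$$\int_E|z-z'|^{1-n}\,dz\lesssim s+\sum_{i\geq1}s^n(is)^{1-n}\lesssim s .$$
As $w$ vanishes on $B_{1/2}$, we have $w(z)\lesssim\int_{B_{40}}|\nabla w(z')||z-z'|^{1-n}dz'$ by \cite[Lemma 7.16]{gt}. Integrating over $E$ gives
$$\int_{B_{40}}|\nabla w|\gtrsim FJs^{n-1}\sim Fh^{n-1}J^{2-n}\sim F^{1-\theta}h^{n-1},$$
and \eqref{Fh} finishes the proof.
\end{proof}

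\subsection{Comparison with the nodal volume.} We need one classical fact.

\begin{lemma}\label{l4}
Let $B(x,r)\subset B_1$. If $u$ has a zero in $B(x,r/10)$ and $\sup_{B(x,0.32r)}|u|\leq e^N\sup_{B(x,0.01r)}|u|$, then $\mu(B(x,r/3))\geq c(N)r^{n-1}$.
\end{lemma}

\begin{proof}
Let $z$ be the zero. We may assume that $\sup_{B(x,0.32r)}|u|=1$ and, after a change of sign, that $\sup_{B(z,0.11r)}u\geq e^{-N}$.
Harnack's inequality for $u-\inf_{B(z,0.2r)}u$ shows that this infimum is at most $-ce^{-N}$. By the gradient estimate, $B(x,r/3)$ contains two balls of radius $ce^{-N}r$
on which $u$ has opposite signs. Every segment joining them meets $Z$. The claim follows by projecting along the line through their centers.
\end{proof}

Given a large number $N_0$, call a pair $(y,s)$ \emph{bad} if $N(y,s)\geq N_0$. Put $d(x)=10^{-5}(1-|x|)$ and
$$\rho(x)=\min\Big\{d(x),\ \inf_{(y,s)\text{ bad}}\big(|x-y|+s\big)\Big\},\qquad v(x)=\Phi\big(x,\rho(x)/100\big).$$
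Since $\Phi$ is Lipschitz, the radii of bad pairs are bounded away from zero. So $\rho$ is positive and $1$-Lipschitz in $B_1$. The function $v$ is Lipschitz and $v\geq\log u_\kappa$.

\begin{proposition}
If $N_0$ is large enough and $\varepsilon$ is small enough, depending only on $n$ and $\alpha$, then
$$\int_{B_{1/2}}\Big(|\nabla v|+\frac1\rho\Big)\lesssim1+\mu(B_1).$$
\end{proposition}

\begin{proof}
In this proof constants are independent of $N_0$ unless the dependence is displayed. We assume that $\varepsilon N_0\leq\eta$ and $\mu(B_1)<\infty$.
Fix $x_0\in B_1$ and write $d=d(x_0)$ and $B=B(x_0,d)$.\\

\textit{The variation is controlled by $1/\rho$ and $\mu$.} Let $v$ be differentiable at $x$ and write $\rho=\rho(x)$. If $\sup_{B(x,\rho/100)}|u|<\kappa$, then $\nabla v(x)=0$. Otherwise
$$|\nabla v(x)|\leq2\,\frac{\sup_{B(x,\rho/50)}|\nabla u|}{\sup_{B(x,\rho/100)}|u|}.$$
If $u$ has no zero in $B(x,\rho/10)$, this is $\lesssim1/\rho$ by Harnack's inequality. If it has one, we use that $(x,\rho/100)$ is not bad. Then $|\nabla v(x)|\lesssim e^{N_0}/\rho$,
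and Lemma \ref{l4} applies. In all cases
$$|\nabla v(x)|\leq\frac C{\rho(x)}+C(N_0)\frac{\mu(B(x,\rho(x)/3))}{\rho(x)^n}.$$
If $|x-z|\leq\rho(x)/3$, then $\rho(z)\sim\rho(x)$. So Fubini's theorem gives
\begin{equation}\label{first}
\int_B|\nabla v|\leq C\int_B\frac1\rho+C(N_0)\mu(B_1).
\end{equation}

\textit{The integral of $1/\rho$ is controlled by a small multiple of the variation.} The points with $\rho(x)=d(x)$ contribute $O(1)$ to $\int_B1/\rho$.
Let $x\in B$ have $\rho(x)<d(x)$, and let $r_1\leq200d$ be the smallest integer power of $32$ with $r_1\geq4\rho(x)$. There is a bad pair with $|x-y|+s\leq r_1/2$.
Hence $N(x,r_1)\geq N_0/C_0$, since otherwise Lemma \ref{l1} would apply at $(x,r_1)$ and give $N(y,s)<N_0$.

Put $p=2/(1-\theta)$. Among the powers of $32$ in $[r_1,200d]$, let $r=r(x)$ be the smallest one that maximizes $N(x,r)r^{-p}$, and write $N=N(x,r)$.
Then $N\geq(N_0/C_0)(r/r_1)^p$, so $1/\rho(x)\lesssim N^{1/p}/r$. On $B(x,r/2)$ we have $\rho\leq r$ and therefore $v\leq\Phi(x,r)$. Lemma \ref{l3} now gives
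\begin{equation}\label{point}
\frac1{\rho(x)}\lesssim N^{-1/p}\,r^{-n}\int_{B(x,40r)\cap\{v>\Phi(x,r)\}}|\nabla v| .
\end{equation}
Let $X_{r,i}$ be the set of these $x$ with $r(x)=r$ and $2^i\leq N(x,r)<2^{i+1}$. It is empty unless $2^{i+1}>N_0/C_0$. Let $Y_{r,i}\subset B(x_0,10^4d)$ be the union,
over $x\in X_{r,i}$, of the domains of integration in \eqref{point}. By Fubini's theorem,
\begin{equation}\label{XY}
\int_{X_{r,i}}\frac1\rho\lesssim2^{-i/p}\int_{Y_{r,i}}|\nabla v| .
\end{equation}

We claim that, for fixed $i$, a point $y$ lies in $Y_{r,i}$ for at most $C(1+i)$ values of $r$. We may discard the $O(1)$ values with $32^2r>200d$ and the $O(1+i)$ values with
$r^\alpha2^{(i+1)(1-\alpha)/2}>1$. For a remaining value, take $x\in X_{r,i}$ with $|x-y|<40r$ and $v(y)>\Phi(x,r)$, and consider the interval
$$I_r=[\Phi(y,40r),\Phi(y,1280r)].$$
Since $\rho(y)\leq41r$, its left endpoint is at least $v(y)$. The maximality of $r(x)$ gives $N(x,32r)+N(x,32^2r)\lesssim2^i$. So its right endpoint is at most
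$$\Phi(x,32^3r)\leq\Phi(x,r)+C2^i\leq v(y)+C2^i .$$
Moreover $N(y,40r)\geq2^i/C_0$, since otherwise Lemma \ref{l1} would apply at $(y,40r)$ and give $N(x,r)<2^i$. For large $N_0$ the interval $I_r$ thus has length $\gtrsim2^i$.
The intervals $I_r$ have disjoint interiors and lie in $[v(y),v(y)+C2^i]$, so there are $O(1)$ of them. This proves the claim.

Summing \eqref{XY}, we obtain
\begin{equation}\label{second}
\int_B\frac1\rho\leq C+\omega(N_0)\int_{B(x_0,10^4d)}|\nabla v|,\qquad\omega(N_0)=C\sum_{2^{i+1}>N_0/C_0}(1+i)2^{-i/p}.
\end{equation}

\textit{Absorption.} Let $W=\sup_{x\in B_1}\int_{B(x,d(x))}|\nabla v|$, which is finite because $v$ is Lipschitz. The ball $B(x_0,10^4d)$ is covered by $O(1)$ balls $B(x,d(x))$.
So \eqref{first} and \eqref{second} give
$$W\leq C+C\omega(N_0)W+C(N_0)\mu(B_1).$$
We fix $N_0$ with $C\omega(N_0)\leq1/2$, and then fix $\varepsilon$. It follows that $W\lesssim1+\mu(B_1)$, and \eqref{second} gives the same bound for $\int_B1/\rho$.
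Finally, $B_{1/2}$ is covered by $O(1)$ such balls $B$.
\end{proof}

\subsection{Conclusion.}\label{concl}
Combine the Proposition with Lemma \ref{l3} at $x=0$, $r=0.01$, and let $\kappa\to0$. If $\mu(B_1)<\infty$, we obtain
\begin{equation}\label{local}
\log\frac{\sup_{B_{0.32}}|u|}{\sup_{B_{0.01}}|u|}\lesssim\big(1+\mu(B_1)\big)^{\frac1{1-\theta}}.
\end{equation}
If $u(0)=0$ and $\mu(B_1)\leq1$, then \eqref{local} allows us to use Lemma \ref{l4} with a bounded $N$. Hence
\begin{equation}\label{nad}
u(0)=0\quad\Longrightarrow\quad\mu(B_1)\gtrsim1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t2}]
Constants may now depend on $\Lambda$. For a small constant $a$ and $x\in B_{5/4}$, the ellipsoid $\mathcal E_x=x+aA(x)^{1/2}B_1$ lies in $B_{3/2}$, and
\eqref{small} holds after we map it affinely onto $B_1$. If $|x-x'|\leq ca$, then the concentric dilates satisfy $0.01\mathcal E_{x'}\subset0.32\mathcal E_x$.
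Applying \eqref{local} along a chain of $O(1)$ ellipsoids that starts at the origin gives
\begin{equation}\label{chain}
\log\frac{\sup_{B_{5/4}}|u|}{\sup_{B_{1/4}}|u|}\lesssim\big(1+\mu(B_{3/2})\big)^{\frac1{1-\theta}}.
\end{equation}
This does not require $u(0)=0$. If $u(0)=0$, then \eqref{nad} in $\mathcal E_0$ gives $\mu(B_{3/2})\gtrsim1$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Constants may now depend on $(M,g)$. Let $R=c_0\lambda^{-1/2}$ with $c_0$ small. Around $q\in M$ take coordinates with $g(q)=I$ and rescale them by $R$. The equation becomes
$$\dv(a\nabla u)+c_0^2bu=0\quad\text{in }B_2,\qquad b=\sqrt{\det g},\quad a=bg^{-1},\quad\|a-I\|_{C^\alpha}\lesssim R^\alpha .$$
The solution $\varphi$ of this equation with boundary value $1$ satisfies $\|\varphi-1\|_{C^1(B_{3/2})}\lesssim c_0^2$. The quotient $w=u/\varphi$ solves $\dv(\varphi^2a\nabla w)=0$ and
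has the same zeros as $u$. For small $c_0$, condition \eqref{small} holds, $\frac12\leq\varphi\leq2$, and distances in the chart agree with $d_g/R$ up to a factor $2$.

By \eqref{nad}, $\mu(B(q,2R))\gtrsim R^{n-1}$ for every $q\in Z$. A ball without zeros has first Dirichlet eigenvalue at least $\lambda$, so $Z$ is $C\lambda^{-1/2}$-dense in $M$.
Packing with disjoint balls gives $\mu(B)\gtrsim\lambda^{1/2}\vol(B)$ for all balls $B$ of radius at least $C\lambda^{-1/2}$, with a larger $C$. In particular $\mu(M)\gtrsim\lambda^{1/2}$.

Let $D\geq D_0=4e^{N_0}$, and let $x$ be a point of the coordinate ball $B_{1/2}$ with $r_D(x)<r<R/1000$. Some geodesic ball $B(y,s)$ with $d_g(x,y)+s\leq r$ violates the doubling
inequality. In the chart, the pair $(y,s/(2R))$ is then bad for $w$ for all small $\kappa$. Thus $\limsup_{\kappa\to0}\rho(x)\leq2r_D(x)/R$. The Proposition and Fatou's lemma give
$$\int_{B(q,R/4)}\frac{dx}{r_D(x)}\lesssim R^{n-1}+\mu(B(q,2R)).$$
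Summing over a cover with bounded overlap, we find $\int_M dx/r_D\lesssim\lambda^{1/2}+\mu(M)\lesssim\mu(M)$.

For the reverse inequality let $g$ be smooth. We use two results of Hardt \& Simon \cite{hs}. First, the set $\{u=0=|\nabla u|\}$ has dimension at most $n-2$.
Second, if $r\leq\lambda^{-1/2}$ and all balls inside $B(x,r)$ have doubling constant at most $D$, then $\mu(B(x,cr))\leq Cr^{n-1}$, where $c<1/2$ and $C$ depend only on $(M,g)$ and $D$.
Since $D$ is large, $r_D>0$ wherever $u\neq0$ or $\nabla u\neq0$. So $\mu(\{r_D=0\})=0$. As $r_D$ is $1$-Lipschitz, Fubini's theorem gives
$$\mu(M)\lesssim\int_{\{r_D>0\}}\frac{\mu(B(x,cr_D(x)))}{r_D(x)^n}\,dx\lesssim\int_M\frac{dx}{r_D(x)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of the Corollary]
The function $u(x)e^{\sqrt\lambda t}$ is harmonic on $M\times\R$. Apply \eqref{chain} to it at scale $r$, in dimension $n+1$ and with $\alpha=1$. This gives
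$$\log\frac{\sup_{B(x,r)}|u|}{\sup_{B(x,r/2)}|u|}\lesssim1+r\lambda^{1/2}+r^{1-n}\mu(B(x,2r)).$$
By Theorem \ref{t1}, the last term dominates the other two.
\end{proof}

\section{Thin nodal sets}
This section proves Theorem \ref{t3}. We construct a solution $w$ that is supported in a tube and grows exponentially along it. The nodal set of $w-1$ then lies inside the tube.
To make $w$ vanish at the wall, we pass through modes of increasing frequency. This mechanism goes back to Pli\'s \cite{pl} and Miller \cite{mi}; see also \cite{ma,fi}.
Here we have to keep track of the sharp H\"older norm and of the area of a level set.

\begin{proof}[Proof of Theorem \ref{t3}]
Write points of $\R^n$ as $(x,r\omega)$ with $x\in\R$, $r\geq0$ and $\omega\in\mathbb S^{n-2}$. Fix a small $\epsilon>0$, on which constants may depend, and let $J$ be a large integer. For $j\geq J$ put
$$F_j=j^{2+2\epsilon},\quad k=F_J,\quad p_j=F_j-k,\quad\delta_j=j^{-1-\epsilon},\quad\Lambda_j=(p_{j+1}-p_j)\delta_j\sim j^\epsilon .$$
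Let $r_J=1$ and $r_{j+1}=r_j+6\delta_j$. Then $r_j$ increases to a limit $r_\infty\leq2$. On the $j$-th shell $r_j\leq r\leq r_{j+1}$ we write $r=\bar r_j+t\delta_j$ with $|t|\leq3$.
Define affine functions of $r$ by
$$\phi_J=-\tfrac{n-2}2\log k,\qquad\phi_{j+1}=\phi_j-(p_{j+1}-p_j)(r-\bar r_j).$$
Thus $\phi_j'=-p_j$, and $\phi_{j+1}=\phi_j-\Lambda_jt$ on the $j$-th shell.\\

\textit{Radial modes.} Let $z_j=p_j-ik$, so that $|z_j|\sim F_j$. With the Bessel function $K_{(n-3)/2}$ put
$$H_j(r)=c_j\,r^{-\frac{n-3}2}K_{\frac{n-3}2}(z_jr),\qquad W_j=\re\big(e^{iz_jx}H_j(r)\big).$$
The functions $W_j$ are harmonic for $r>0$ and do not depend on $\omega$. By the standard asymptotics, on $[1,2]$ we have $H_j'=-z_jH_j(1+O(F_j^{-1}))$, and we can choose $c_j\in\mathbb C$ with
$|H_j|\sim e^{\phi_j}$. Consequently
$$|\nabla W_j|\sim F_je^{kx+\phi_j}\qquad\text{for }1\leq r\leq2.$$
As $p_J=0$, we can choose $c_J$ so that $W_J=e^{kx}\mathcal J(kr)$, where $\mathcal J(r)$ is the mean of $\cos(r\omega_1)$ over $\mathbb S^{n-2}$. This function is harmonic in all of $\R^n$. For $r\leq1$ we set $w=W_J$ and $A=I$.\\

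\textit{Angular modes.} On the $j$-th shell let $\ell=\lfloor\bar r_j|z_j|\rfloor$ and $\sigma=\ell(\ell+n-3)$. Let $Y$ be the zonal harmonic of degree $\ell$ on $\mathbb S^{n-2}$, normalized by $Y(\text{pole})=\max|Y|=1$.
In the polar angle $\vartheta$, the equation for $Y$ shows that $(\sigma Y^2+Y'^2)\sin^{2(n-3)}\vartheta$ is nondecreasing on $(0,\pi/2)$. Also $Y\geq1/2$ for $\vartheta\leq1/(2\ell)$ by Bernstein's inequality.
By symmetry, $|Y|+|\nabla Y|\geq\ell^{-C}$ everywhere. Put
$$b=\phi_j+\Lambda_j(5-3t^2),\qquad U=e^{kx+b(r)}Y(\omega).$$
Then $|\nabla U|\geq F_j^{-C}e^{kx+b}$. Consider the operator
$$L_a=\partial_x^2+\partial_r^2+\frac{n-2}r\partial_r+\frac{a(r)}{r^2}\Delta_\omega=\dv(A_0\nabla\,\cdot\,),$$
where $A_0$ is $a(r)$ times the identity in the angular directions and the identity in the other two. It annihilates $W_j$ and $W_{j+1}$ for every $a$. It annihilates $U$ wherever $a$ equals
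$$\tilde a=\frac{r^2}\sigma\Big(k^2+b'^2+b''+\frac{n-2}rb'\Big).$$
We have $b'=-p_j+O(F_j/j)$, $b''=O(F_j/(j\delta_j))$ and $b'''=0$. Hence $|\tilde a-1|+\delta_j|\tilde a'|\lesssim1/j$.\\

\textit{Gluing.} Fix piecewise polynomial $C^4$ functions $\chi(t)$ and $\tilde\chi(t)$ with values in $[0,1]$. We require $\chi=1$ for $t\leq-1$, $\chi=0$ for $t\geq1$, $\tilde\chi=1$ for $|t|\leq2$, and
$\tilde\chi=0$ for $|t|\geq5/2$. On the $j$-th shell set
$$w=\chi W_j+(1-\chi)W_{j+1}+\tilde\chi U,\qquad a=1+\tilde\chi(\tilde a-1).$$
The error $L_aw$ vanishes outside the following three zones. In each of them one exact solution dominates:
\begin{align*}
b&\geq\max(\phi_j,\phi_{j+1})+\Lambda_j&&\text{for }|t|\leq1,\\
\phi_j&\geq b+\Lambda_j&&\text{for }-5/2\leq t\leq-2,\\
\phi_{j+1}&\geq b+\Lambda_j&&\text{for }2\leq t\leq5/2 .
\end{align*}
Let $\mathcal A$ be the amplitude of the dominant term, that is, $e^{kx+b}$, $e^{kx+\phi_j}$ or $e^{kx+\phi_{j+1}}$ respectively. Each derivative costs at most a factor $CF_j$, and $e^{-\Lambda_j}$ decays faster than any power of $F_j$.
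So in these zones $|\nabla w|\geq F_j^{-C}\mathcal A$ and $|\nabla^2w|\leq F_j^C\mathcal A$.

The error comes only from the subordinate terms. It is a sum of at most two expressions $\re(e^{\zeta x}f(r,\omega))$ with $\re\zeta=k$. Let $\xi$ be the vector field whose $x$-component is the corresponding sum of the
$-\re(\zeta^{-1}e^{\zeta x}f)$, and whose other components vanish. Then $\xi$ is supported in the three zones, $\dv\xi=-L_aw$, and $|\xi|+|\nabla\xi|\leq F_j^Ce^{-\Lambda_j}\mathcal A$. The symmetric matrix
$$A_1=\frac{\xi\otimes\nabla w+\nabla w\otimes\xi}{|\nabla w|^2}-\frac{(\xi\cdot\nabla w)\,\nabla w\otimes\nabla w}{|\nabla w|^4},$$
extended by zero, satisfies $A_1\nabla w=\xi$ and $|A_1|+|\nabla A_1|\leq F_j^Ce^{-\Lambda_j}$. So $A=A_0+A_1$ satisfies $\dv(A\nabla w)=0$ and $|A-I|+\delta_j|\nabla A|\lesssim1/j$, and it equals $I$ near the boundary of the shell.
For $r\geq r_\infty$ put $w=0$ and $A=I$. If $\alpha(1+\epsilon)<1$, then
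\begin{equation}\label{hold}
\|A-I\|_{L^\infty}\lesssim J^{-1},\qquad[A]_{C^\alpha(\R^n)}\lesssim\sup_{j\geq J}j^{-1}\delta_j^{-\alpha}=J^{-1+\alpha+\alpha\epsilon}.
\end{equation}

Let $S_j=\sum_{J\leq i\leq j}F_i\delta_i$, where $F_i\delta_i=i^{1+\epsilon}$. We have $\phi_j(r_j)\leq-6\sum_{J\leq i<j}p_i\delta_i\leq k-6S_{j-1}$. Therefore, on the $j$-th shell,
\begin{equation}\label{env}
\log|w|\leq kx+k-6S_{j-1}+Cj^\epsilon\leq k(x+3)-S_j .
\end{equation}
The same bound holds for $\nabla w$ up to a factor $F_j^C$. Hence $w\in C^1(\R^n)$, and $w$ is a weak solution in all of $\R^n$.\\

\textit{The level set.} Let $L\geq1$ and $\Sigma=\{w=1,\ |x|\leq2L\}$. By \eqref{env}, $\Sigma$ only meets the core $r\leq1$ and the shells with $S_j\leq5kL$. Where the cutoffs are polynomials, $w-1$ is real-analytic
and does not vanish on an entire line parallel to the $x$-axis. By the area formula and Crofton's formula, we may therefore bound $\HH(\Sigma)$ by counting the intersections of $\Sigma$ with almost every $x$-line,
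radial segment and great circle.

On a great circle in the $j$-th shell, $w-1$ is a trigonometric polynomial of degree $\lesssim F_j$. For the other two families we use Gabrielov's uniform finiteness theorem \cite{bm}: if $h(s,\pi)$ is real-analytic near
$[0,1]\times\Pi$, with $\Pi$ a compact box, then those functions $h(\cdot,\pi)$ that do not vanish identically have a bounded number of zeros in $[0,1]$. Take an axial or radial segment of length at most $1/F_j$ on which the cutoffs are polynomials,
and rescale it to $[0,1]$. The cutoffs become polynomials with bounded coefficients. Up to constant factors, $e^b$ and the exponentials in $x$ become exponentials of such polynomials, and $H_j,H_{j+1}$ become solutions of
$$H''+\frac{(n-2)\gamma}{1+\gamma s}H'=\zeta H,\qquad0\leq\gamma\leq\tfrac12,\quad|\zeta|\lesssim1,$$
with bounded initial data. So a constant multiple of $w-1$ belongs to one fixed family $h(\cdot,\pi)$, and it has $O(1)$ zeros on the segment.

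Since $F_j\delta_j\geq1$, all three counts are $O(F_j)$ per unit length. The part of $\Sigma$ in the $j$-th shell thus has area $\lesssim F_j\delta_jL$. In the core, $\Sigma$ is rotationally symmetric, meets each $x$-line at most once,
and meets each radius $O(k)$ times, because $\mathcal J'$ has $O(k)$ zeros in $[0,k]$. This part has area $\lesssim kL$. Summing over the shells with $S_j\leq5kL$, we obtain
$$\HH(\Sigma)\lesssim kL^2 .$$

\textit{Rescaling.} Take $L=J^{\frac{1-\alpha}\alpha-2\epsilon}$, which tends to infinity if $\epsilon$ is small. Put $u_J=w(L\,\cdot)-1$ and $A_J=A(L\,\cdot)$. Then $u_J(0)=0$, and \eqref{hold} gives
$\|A_J-I\|_{C^\alpha}\lesssim J^{-\alpha\epsilon}$. On the axis $w=e^{kx}$, and everywhere $|w|\leq e^{k(x+3)}$. Hence $\mathcal N_J\sim kL=J^{(1+\alpha)/\alpha}$ and $L\gtrsim\mathcal N_J^{\beta-2\epsilon}$. Finally,
$$\HH(\{u_J=0\}\cap B_2)\lesssim kL^2\cdot L^{1-n}\sim\mathcal N_JL^{2-n}\lesssim\mathcal N_J^{\,1-\theta+2(n-2)\epsilon}.$$
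It remains to choose $\epsilon$ with $2(n-2)\epsilon<\epsilon_0$.
\end{proof}

\section{Comments and conjectures}

\subsection{Dependence on the geometry.} Theorem \ref{t1} also gives uniform constants for smooth metrics. Suppose that $\mathrm{Ric}\geq-K$ and that the injectivity radius is at least $i_0$.
Anderson \& Cheeger \cite{ac} showed that, for every $\alpha<1$, there are harmonic charts whose size and $C^\alpha$ bounds depend only on $n,\alpha,K,i_0$. Fix $\alpha=\frac{n-2}{n-1}$.
For large $\lambda$, the manifold enters our proof only through these charts at the scale $\lambda^{-1/2}$. Therefore
$$\HH(Z)\geq c(n)\vol(M)\,\lambda^{1/2}\qquad\text{for all }\lambda\geq\lambda_0(n,K,i_0).$$
No upper bound on the curvature is needed. We do not know whether the dependence on $i_0$ can be removed.

\subsection{The critical exponent.} At $\theta=1$ the selection of the interval in Lemma \ref{l3} breaks down. A tube that narrows while its growth rate increases appears to exploit this, which suggests the following.

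\begin{conjecture}
For $n\geq4$, Nadirashvili's conjecture fails for coefficients of class $C^{\frac{n-3}{n-1}}$. For $n=3$ it fails for continuous, uniformly elliptic coefficients.
\end{conjecture}

\subsection{Closed manifolds below the threshold.} An eigenfunction attains its maximum, so a tube like that of Section 4 has to end in a region of very large amplitude, and this region carries nodal volume of its own.
The global bound $\HH(Z)\gtrsim\lambda^{1/2}$ may therefore survive somewhat below $\alpha=\frac{n-3}{n-1}$. Whether it holds for every H\"older metric in dimensions $n\geq4$ remains open. We expect that it does not.

\end{document}
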